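# Symplectic Noether inequality and boundedness of Betti numbers

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

In [L1], T.-J. Li proved that a relatively minimal genus $g$ Lefschetz fibration over $S^2$ has $c_1^2\ge 2-2g$, unless it is rational or ruled. He also introduced the symplectic Kodaira dimension. In Kodaira dimension zero the Betti numbers were later bounded by Morgan and Szabó [MS], Bauer [Ba] and Li [L2]. Those proofs use the quaternionic symmetry of a spin structure, so they need the canonical class $K$ to be torsion.

For algebraic surfaces, boundedness has nothing to do with the vanishing of $K$: polarized surfaces with given numerical invariants form a bounded family [KoM]. We prove the symplectic analogue for Betti numbers, in every non-negative Kodaira dimension and for every fundamental group.

**Theorem 1.** There is a universal constant $C$ with the following property. Let $(M,\omega)$ be a closed minimal symplectic four-manifold with $[\omega]$ integral. If $M$ is not rational or ruled, then
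$$b_1(M)+b_2(M)\le C\,(K^2+K\cdot\omega+1).$$
If $b^+>1$ and $K$ is not torsion, the same holds for the Betti numbers mod $2$.

Neither term on the right can be dropped. The elliptic surface $E(n)$ has $K^2=0$, $b_2=12n-2$ and an integral Kähler form with $K\cdot\omega=n-2$. The pencils of Baykur and Van Horn-Morris [BV] have bounded $K\cdot\omega$ and unbounded $b_2$.

The method also applies to manifolds with boundary. Ozbagci and Stipsicz [OS] conjectured that the Stein fillings of a contact three-manifold realize only finitely many Euler numbers $e$ and signatures $\sigma$. This is false (see [BV]). It is known that $2e+3\sigma$ is bounded below [St], [LMY], and that finiteness holds when there is a Calabi–Yau cap [LMY]. We show that the growth of $2e+3\sigma$ is the only way in which the conjecture can fail.

**Theorem 2.** Let $(Y,\xi)$ be a closed connected contact three-manifold. There is a constant $C_Y$ such that every exact filling $W$ satisfies
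$$b_1(W)+b_2(W)\le 11\,\big(2e(W)+3\sigma(W)\big)+C_Y .$$
In particular, the exact fillings with torsion first Chern class have bounded Betti numbers.

The closest earlier work concerns closed manifolds with $b_1=0$. Write $\chi=(e+\sigma)/4$. Together with Taubes' constraints, the superconformal simple type relations of Mariño, Moore and Peradze [MMP] give the sharper bound $\chi\le K^2+K\cdot\omega+2$ in that case. These relations are derived in [FKLM] and [FL], under hypotheses on the gluing of $SO(3)$ monopoles. They do not bound $b_1$.

Our proof uses no $SO(3)$ monopoles. Sivek [Si] showed, for $b_1=0$, that $K$ occurs in the Donaldson series. We compute the leading coefficient exactly and find the power of $2$ predicted by Witten. On the other hand, $H^1(M;\mathbf F_2)$ acts on the instanton moduli spaces, so its order divides the invariants, up to controlled denominators. Comparing the two powers of $2$ gives a Noether inequality containing $b_1$.

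The constant $C$ is effective but far from sharp. We do not decide Gompf's conjecture $e\ge0$, which is discussed in [L1].

In §2 we collect what is needed about Donaldson invariants. The Noether inequality and Theorem 1 are proved in §3. In §4 we prove Theorem 2 and give applications to mapping class groups and aspherical manifolds.

## §2. Donaldson invariants

Manifolds are connected and oriented, and we identify two-dimensional classes with their Poincaré duals. Let $X$ be a closed four-manifold with $b^+>1$, and let $w\in H^2(X;\mathbf Z)$. The Donaldson invariant is a linear map
$$D^w_X:\ \mathrm{Sym}^*(H_0\oplus H_2)\otimes\Lambda^*H_1\longrightarrow\mathbf Q .$$
It is defined by evaluating the classes $\mu(a)=-\frac14p_1/a$ on moduli spaces of projectively anti-self-dual $U(2)$ connections with $c_1=w$. We always divide by the gauge transformations *of determinant one*. The class of a point is written $x$. For $w=0$ one sets $D^0_X(z)=D^E_{X\#\overline{CP}^2}(Ez)$, where $E$ is the exceptional class. Overall signs will play no role.

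For a surface $\Sigma\subset X$ with symplectic basis $\gamma_1,\dots,\gamma_{2g}$ of $H_1(\Sigma)$, put
$$\theta_\Sigma=\sum_{i=1}^g\gamma_i\gamma_{i+g}\in\Lambda^2H_1(X;\mathbf Q),\qquad \widetilde\Sigma=\Sigma+\tfrac1{16}\theta_\Sigma .$$
The element $\theta_\Sigma$ is the cup product on $H^1(X)$ evaluated on $[\Sigma]$. Hence $\theta_\Sigma$ and $\widetilde\Sigma$ depend linearly on $[\Sigma]$.

We use three known results.

**Theorem 2.1** ([FS1]). There are universal series $B,S\in\mathbf Q[x][[t]]$ such that, for $z$ and $w$ coming from $X$,
$$D^w_{X\#\overline{CP}^2}(e^{tE}z)=D^w_X(Bz),\qquad D^{w+E}_{X\#\overline{CP}^2}(e^{tE}z)=D^w_X(Sz).$$
At $x=2$ they are $B=e^{-t^2/2}\cosh t$ and $S=e^{-t^2/2}\sinh t$.

**Theorem 2.2** ([Mu]). Let $\Sigma\subset X$ have genus $g\ge1$ and square zero, with $w\cdot\Sigma$ odd. Put $\alpha=2\Sigma$, $\beta=-4x$ and $\gamma=-2\theta_\Sigma$. Define polynomials by $\zeta^\pm_0=1$ and
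$$\zeta^\pm_{r+1}=\alpha\zeta^\pm_r+r^2\big(\beta\pm(-1)^r8\big)\zeta^\pm_{r-1}+2r(r-1)\gamma\,\zeta^\pm_{r-2}.$$
Then $(D^w_X\pm D^{w+\Sigma}_X)(\zeta^\pm_rz)=0$ whenever $r\ge g$ and $z$ comes from $X-\Sigma$.

Muñoz states the upper sign. The lower sign follows because $D^w_X$ and $D^{w+\Sigma}_X$ are supported in degrees which differ by $4$ modulo $8$.

**Theorem 2.3** ([KM2], §7). Let $Y$ be a closed three-manifold, and let $w$ be odd on a surface $\Sigma\subset Y$ of genus $g\ge1$. On the instanton homology $I(Y)_w$ with complex coefficients, the simultaneous eigenvalues of $\mu(\Sigma)$ and $\mu(x)$ are among
$$\big(2k\,i^r,\ 2(-1)^r\big),\qquad 0\le k\le g-1,\quad 0\le r\le3.$$
If $Y=S^1\times\Sigma$ and $w$ is dual to $S^1\times\{pt\}$, the generalized eigenspace $V_g$ for $(2g-2,2)$ is one-dimensional.

In the situation of Theorem 2.2, $D^w_X$ is the pairing in $I(S^1\times\Sigma)_w$ of the relative invariants of $D^2\times\Sigma$ and of its complement. For $g\ge2$, let $\tau(X,\Sigma,w)$ be twice the pairing of their components in $V_g$. The operator $\theta_\Sigma$ is nilpotent, so it is zero on $V_g$. Thus $\tau$ is the coefficient of $e^{(2g-2)t}$ in the exponential polynomial
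$$\Phi(t)=D^w_X\big((1+\tfrac x2)\,e^{t\widetilde\Sigma}\big).$$

We now prove three lemmas for use in §3.

**Lemma 2.4.** Suppose $X$ contains a surface $G$ of genus $2$ and square $2$, and that $w\cdot G$ is even. Then $D^w_X((x^2-4)z)=0$ for every polynomial $z$ in $x$, in $H_1(X)$ and in classes orthogonal to $G$.

*Proof.* The ideal generated by the $\zeta_r^+$ with $r\ge2$ contains
$$\alpha^2+\beta-8,\qquad \alpha(\beta+8)+\gamma,\qquad \alpha\gamma .$$
Modulo these, $\beta^2-64\equiv-\alpha^2(\beta+8)\equiv\alpha\gamma\equiv0$. The same holds for the lower sign.

Blow up twice, and apply Theorem 2.2 to the surface $G-E_1-E_2$ and the class $w+E_1$. The element $(E_1-E_2)z$ comes from the complement of this surface. Hence
$$D^{w+E_1}\big((x^2-4)(E_1-E_2)z\big)=0.$$
By Theorem 2.1 the left side is $D^w_X((x^2-4)z)$. ∎

When $b_1>0$, the relation $x^2=4$ does not make $\mu(\Sigma)$ semisimple. The next lemma shows that the correction $\theta_\Sigma/16$ does. A correction of this shape appears in the physical formulas of [MM], and the generating function is modelled on Zagier's [Z].

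**Lemma 2.5.** In the situation of Theorem 2.2, suppose that $D^w_X$ and $D^{w+\Sigma}_X$ vanish on $(x^2-4)\mathbf Q[\alpha,\beta,\gamma]$. Then $\Phi(t)$ is a linear combination, with constant coefficients, of the $e^{jt}$ with $j\in\mathbf Z$ and $|j|\le2g-2$.

*Proof.* Fix a sign. The functional $z\mapsto(D^w_X\pm D_X^{w+\Sigma})((1+\frac x2)z)$ vanishes on multiples of $\beta+8$. So it factors through the ring $R=\mathbf Q[\alpha,\gamma]/(\zeta_r:r\ge g)$, where
$$\zeta_{r+1}=\alpha\zeta_r-16r^2\epsilon_r\zeta_{r-1}+2r(r-1)\gamma\zeta_{r-2}$$
and $\epsilon_r$ is alternately $0$ and $1$. The recursion puts $\gamma\zeta_r$ in the ideal $(\zeta_{r+1},\zeta_{r+2},\zeta_{r+3})$. Therefore $\gamma^g=0$ in $R$.

Write $\sum\zeta_ry^r/r!=U+V$, where $U$ collects the terms with $\epsilon_r=1$. Both $U$ and $V$ are polynomials in $R[y]$. The recursion says that
$$U'=(\alpha+2\gamma y^2)V,\qquad (1+16y^2)V'+16yV=(\alpha+2\gamma y^2)U .$$
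Substitute $4y=\sinh s$ and put $P=U+V\cosh s$. Then $P(0)=1$ and
$$\frac{dP}{ds}=\Big(\frac\alpha4+\frac\gamma{32}\sinh^2s\Big)P.$$
Integrating, we obtain
$$\exp\Big(\big(\alpha-\tfrac{\gamma}{16}\big)\frac s4\Big)=P\cdot\exp\Big(-\frac{\gamma\sinh2s}{128}\Big).$$

Since $\gamma$ is nilpotent, the right side lies in $R[e^{s},e^{-s}]$. The left side is $e^{t\widetilde\Sigma}$ with $s=2t$. Averaging over the two signs shows that $\Phi$ is a Laurent polynomial in $e^t$. The bound on the exponents follows from Theorem 2.3. ∎

Let $N$ be the nucleus of the K3 surface, that is, a regular neighborhood of a cusp fiber and a section. It is simply connected. Smoothing the union of the section and two regular fibers gives a surface $G\subset N$ of genus $2$ and square $2$.

The action in the next lemma was exploited in [AMR] and [RS].

**Lemma 2.6.** Let $X$ be symplectic with $b^+>1$, and suppose $X$ contains a smoothly embedded copy of $N$. Let $z$ be a polynomial with integer coefficients in elements $4a$, where the $a$ are integral homology classes of dimension at most two. Then $4D^0_X(z)$ is an integer divisible by the order of $H^1(X;\mathbf F_2)$.

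*Proof.* We have $4D^0_X(z)=D^E_{\hat X}(4E\cdot z)$, where $\hat X$ is the blow-up. Since $w=E$ is odd on a sphere, none of the moduli spaces contains a flat connection.

A non-flat anti-self-dual $SO(3)$ connection which is reducible on an open set has holonomy in $O(2)$. Its curvature is then an anti-self-dual harmonic form with values in a flat real line bundle $\lambda$. For a generic metric no such connection exists, provided $b^+(\hat X;\lambda)>0$ for every $\lambda$ ([KM1], §2). This condition holds because $\lambda$ is trivial on $N$ and $G^2>0$.

Fix a generic metric. The moduli spaces are then regular, and each of their connections has trivial stabilizer in the $SO(3)$ gauge group, even after restriction to a connected open set. The group $H^1(X;\mathbf F_2)$ acts on them by tensoring with flat real line bundles. This action is therefore free, and its quotients are the moduli spaces for the full $SO(3)$ gauge group.

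The action preserves orientations. Indeed, the almost complex structure deforms the deformation operator to a complex linear one [D1], and this construction involves only the adjoint bundle.

The classes $4\mu(a)=-p_1/a$ are integral classes of the universal $SO(3)$ bundle. We may thus choose their geometric representatives in spaces of $SO(3)$ connections with trivial stabilizer, over neighborhoods of cycles representing the $a$. All Uhlenbeck limits have trivial stabilizer, so the usual dimension count shows that the cut-down moduli space is finite. It is a union of free orbits, and the sign is constant on each orbit. ∎

## §3. Symplectic Noether inequality

We first compute $\tau$ for Lefschetz fibrations. The tool is Auroux's stable classification.

**Theorem 3.1** ([A]). For each $g\ge3$ there is a genus $g$ Lefschetz fibration $f_0$ over $S^2$, with irreducible fibers and a section, having the following property. Let $f$ and $f'$ be genus $g$ fibrations over $S^2$ with irreducible fibers and distinguished sections. Suppose their Euler numbers, their signatures and the squares of their sections agree. Then $f$ and $f'$ become isomorphic, as fibrations with section, after fiber summing with sufficiently many copies of $f_0$.

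**Proposition 3.2.** Let $g\equiv1 \pmod{12}$ be sufficiently large. Let $X\to S^2$ be a genus $g$ Lefschetz fibration with $b^+>1$, irreducible fibers and a section $E$ of square $-1$. If $F$ is the fiber, then
$$|\tau(X,F,E)|=2^{\,2+K^2-\chi}.$$

*Proof.* We begin with three examples. Take $E(n)$ with irreducible fibers, section $s$ and fiber class $f$. Consider the class $H=as+bf$ for
$$(n,a)=(2,3),\quad(4,3),\quad(4,4).$$
The values of $H^2+K\cdot H$ are $6b-18$, $6b-30$ and $8b-56$. So in each case we can choose $b$ to make the genus equal to $g$. For large $g$ the class $H$ is very ample.

The vanishing cycles of a Lefschetz pencil in $|H|$ are conjugate, and they generate the first homology of the fiber. Hence they are non-separating. Blowing up the base points gives fibrations $X_1,X_2,X_3$ as in the proposition, with
$$(K^2,\chi)=(2-2g,\,2),\quad(8-2g,\,4),\quad(10-2g,\,4).\tag{3.1}$$
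The Donaldson series of $E(n)$ is $e^{Q/2}\sinh^{n-2}f$, where $Q$ is the intersection form [FS2]. By Theorem 2.1, $|\tau|=2^{2-n-H^2}$. This is the asserted value.

Now let $h$ be any genus $g$ fibration with irreducible fibers and a section, and let $w$ be dual to the section. Removing neighborhoods of two regular fibers gives a cobordism from $S^1\times F$ to itself. It acts on the line $V_g$ by a scalar $\rho(h)$. When $b^+>1$ we have $\tau=\tau_0\,\rho(h)$, where $\tau_0$ depends only on $g$.

The examples show that the relative invariant of $D^2\times F$ has a nonzero component in $V_g$, and that $\tau_0\ne0$. A diffeomorphism of $F$ fixing the marked point extends over $D^2\times F$, so it acts on $V_g$ by $\pm1$. Consequently $|\rho|$ is an isomorphism invariant of fibrations with section, and it is multiplicative under fiber sum.

As in [Si], $\rho(h)$ is never zero. The cobordism is a composition of two-handles attached along non-separating curves in fibers. The map of each handle lies in Floer's exact triangle. In the third manifold of the triangle, the fiber class is represented by a surface of genus $g-1$. By Theorem 2.3 the eigenvalue $2g-2$ does not occur there. So each handle induces an isomorphism on the generalized $(2g-2,2)$-eigenspaces.

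The three points (3.1) are affinely independent. Hence there are integers $k>0$ and $k_1,k_2,k_3$ such that
$$k=\sum k_i,\qquad k\,(K^2,\chi)(X)=\sum k_i\,(K^2,\chi)(X_i).$$
Move the terms with $k_i<0$ to the left, and form the two corresponding fiber sums. They have the same number of summands. Therefore their Euler numbers, their signatures and the squares of their sections agree.

By Theorem 3.1 and $\rho(f_0)\neq0$, we get $|\rho(X)|^k=\prod|\rho(X_i)|^{k_i}$. The same relation holds for $|\tau|$ and for $2^{2+K^2-\chi}$. These two quantities agree on the $X_i$, so they agree on $X$. ∎

Call a smoothly embedded copy of $N$ in $(X,\omega)$ an *exact nucleus* if $[\omega]$ vanishes on it. Then $G$ and $[\omega]$ are orthogonal classes of positive square, so $b^+>1$.

**Proposition 3.3.** Let $(X,\omega)$ be a closed symplectic four-manifold with $[\omega]$ integral and with an exact nucleus. Put $n=\omega^2$ and $m=K\cdot\omega$. Then
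$$e^{-nt^2/2}\,D^0_X\big((1+\tfrac x2)\,e^{t\widetilde\omega}\big)=\sum_{j=-m}^{m}a_je^{jt},\qquad |a_m|=2^{\,2+K^2-\chi},$$
where the $a_j$ are constants.

*Proof.* Call the left side $\varphi(t)$. For every large $k$, the class $k[\omega]$ is represented by a connected symplectic surface [D2]. Its square is $b=k^2n$, and its genus satisfies $2g-2=b+km$.

Blow up $b$ points on this surface to obtain a surface $F\subset X'$ of square zero, and take $w=E_1$. The classes $\omega$, $F$ and $E_1$ are orthogonal to $G$. So Lemma 2.4 applies to $D^0_X$, $D^w_{X'}$ and $D^{w+F}_{X'}$. Since $\theta_F=k\theta_\omega$, Theorem 2.1 gives
$$D^w_{X'}\big((1+\tfrac x2)\,e^{t\widetilde F}\big)=\pm\,\varphi(kt)\sinh t\,\cosh^{b-1}t.\tag{3.2}$$

By Lemma 2.5, the left side of (3.2) is a Laurent polynomial in $e^t$. So $\varphi(t)$ is a rational function of $e^{t/k}$ whose poles lie in $\frac{k\pi i}{2}\mathbf Z$. Using both $k$ and $k+1$, we see that $\varphi$ has period $2\pi i$. For $k>4$, no non-empty subset of $\frac{k\pi i}{2}\mathbf Z$ is invariant under translation by $2\pi i$. Hence $\varphi$ has no poles, and it is a Laurent polynomial in $e^t$.

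Its exponents $j$ satisfy $k|j|+b\le2g-2$, that is, $|j|\le m$. Comparing the coefficients of $e^{(2g-2)t}$ in (3.2) gives
$$|a_m|=2^b\,|\tau(X',F,E_1)|.$$

Finally, take for $k$ a large multiple of $24$, and for $F$ a fiber of a Lefschetz pencil with irreducible fibers ([D2], [Sm]). Then $g\equiv1\pmod{12}$, $K_{X'}^2=K^2-b$ and $\chi(X')=\chi$. Proposition 3.2 gives the value of $|a_m|$. ∎

The degree $k$ of the pencil, over which one has no control, has disappeared from this statement. This is what makes the next bound effective.

**Theorem 3.4.** Let $(X,\omega)$ be as in Proposition 3.3, not necessarily minimal. Then
$$b_1(X;\mathbf F_2)+\chi(X)\le K^2+18\,K\cdot\omega+7 .$$

*Proof.* Let $q(y)=\prod_{j=-m}^{m-1}(y-j)$. Apply $q(d/dt)$ to $\varphi$ and set $t=0$. By Proposition 3.3 the result is $(2m)!\,a_m$.

The $r$-th derivative of $e^{ty-nt^2/2}$ at $t=0$ is a polynomial of degree $r$ in $y$ with integer coefficients. Hence
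$$(2m)!\,a_m=D^0_X\big((1+\tfrac x2)\,p(\widetilde\omega)\big)$$
for some $p\in\mathbf Z[y]$ of degree $2m$. Now
$$8\,(1+\tfrac x2)=8+4x,\qquad 2^8\,\widetilde\omega=2^6(4\omega)+\sum(4\gamma_i)(4\gamma_{i+g}).$$
By Lemma 2.6, the number $2^{5+16m}(2m)!\,a_m$ is an integer divisible by $2^{b_1(X;\mathbf F_2)}$. The exponent of $2$ in $(2m)!$ is at most $2m$, and the exponent of $2$ in $a_m$ is $2+K^2-\chi$. The inequality follows. ∎

To prove Theorem 1 we insert an exact nucleus by a symplectic sum of controlled size.

**Lemma 3.5.** For $i=1,2$, let $(M_i,\omega_i)$ have integral symplectic class. Let $C_i\subset M_i$ be connected symplectic surfaces with the same genus $h$, the same area and opposite squares. Then their symplectic sum $X$ has an integral symplectic form, equal to $\omega_i$ outside a small neighborhood of $C_i$, such that
$$K_X^2=\sum(K_i+C_i)^2,\qquad K_X\cdot\omega_X=\sum(K_i+C_i)\cdot\omega_i,$$
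$$\chi(X)=\chi(M_1)+\chi(M_2)+h-1 .$$
Moreover $\pi_1(X)$ maps onto $\pi_1(M_1\cup_CM_2)$, where $C=C_1=C_2$.

*Proof.* Let $c:X\to M_1\cup_CM_2$ collapse the normal circles. It is onto on $\pi_1$. In Gompf's construction [G1], the symplectic class is $c^*\Omega$ for a class $\Omega$ restricting to the $[\omega_i]$. The canonical class is the pull-back of a class restricting to the $K_i+C_i$. This gives the first two formulas. The third follows by computing $e$ and $\sigma$.

By the Mayer–Vietoris sequence, $\Omega$ differs from an integral class by the coboundary of a class $[\eta]\in H^1(C;\mathbf R)$. The pull-back of this difference is represented by $du\wedge\eta$. Here $u$ is a cut-off function of the moment map in a standard circle-invariant neighborhood of $C_1$.

The forms $\omega\wedge du\wedge\eta$ and $(du\wedge\eta)^2$ vanish. So adding any multiple of $du\wedge\eta$ keeps the form symplectic. In this way we make its class integral, without changing the formulas. ∎

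*Proof of Theorem 1.* By [T] and [Liu], we have $K^2\ge0$ and $K\cdot\omega\ge0$. Also
$$K^2=4-4b_1+5b^+-b^-.\tag{3.3}$$
If $b^+=1$, this gives $4b_1+b^-\le9$. If $K$ is torsion, then $b_1\le4$ and $b_2\le22$ by [Ba], [L2]. So assume that $b^+>1$ and that $K$ is not torsion.

By [T], $K$ is represented by a non-empty embedded symplectic surface. Let $\Sigma$ be a component, with square $n$ and area $a$. Since $M$ is minimal, $\Sigma$ has genus $n+1$, and
$$0\le n=K\cdot \Sigma\le K^2,\qquad 0<a\le K\cdot\omega .$$
We will use the fact that $E(2)$ contains a copy of $N$ disjoint from a given section and a regular fiber ([GS]). The same then holds for its fiber sums with other elliptic fibrations with section.

*Case $n=0$.* Sum $M$ along $\Sigma$ with $E(2)$ along a fiber, using the Kähler class $a(s+3f)$. The sum $X$ has an exact nucleus, and
$$K_X^2=K^2,\qquad \chi(X)=\chi+2,\qquad K_X\cdot\omega_X=K\cdot\omega+2a.$$
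Moreover $b_1(X;\mathbf F_2)\ge b_1(M;\mathbf F_2)-2$.

*Case $n>0$.* Take a symplectic push-off of $\Sigma$ meeting $\Sigma$ positively and transversely, and smooth the intersections. This gives a connected symplectic surface in the class $2\Sigma$, of genus $3n+1$, square $4n$ and area $2a$.

Let $Z$ be a generic Weierstrass elliptic surface over a curve of genus $3n+1$, with $\chi(Z)=4n$. Its section $s$ has square $-4n$, and $K_Z=10nf$. By Nakai's criterion the class $s+(4n+2a)f$ is ample, and it has degree $2a$ on $s$. As a smooth fibration, $Z$ is the fiber sum of $E(4n)$ and a product.

Sum $M$ and $Z$ along these two surfaces. The result $X$ has an exact nucleus, and
$$K_X^2=K^2+24n,\qquad\chi(X)=\chi+7n,\qquad K_X\cdot\omega_X=K\cdot\omega+4a+10n .$$
Since $Z$ retracts onto $s$, we have $b_1(X;\mathbf F_2)\ge b_1(M;\mathbf F_2)$.

In both cases Theorem 3.4 gives
$$b_1(M;\mathbf F_2)+\chi(M)\le198\,K^2+90\,K\cdot\omega+7 .$$
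Since $2\chi=1-b_1+b^+$ and $b_1\le b_1(M;\mathbf F_2)$, we have
$$b_1(M;\mathbf F_2)+b^+(M)\le2\big(b_1(M;\mathbf F_2)+\chi(M)\big).\tag{3.4}$$
This bounds $b_1(M;\mathbf F_2)$ and $b^+$. Then (3.3) bounds $b^-$. Finally $b_2(M;\mathbf F_2)=e-2+2b_1(M;\mathbf F_2)$. Theorem 1 is proved. ∎

## §4. Exact fillings and other applications

For exact fillings the number $K\cdot\omega$ is determined by a cap. Theorem 3.4 then becomes a Noether inequality with constant error. Note that $4(K^2-\chi)=7e+11\sigma$.

**Proposition 4.1.** For each closed connected contact three-manifold $(Y,\xi)$ there is a constant $c$ such that every exact filling $W$ satisfies
$$7e(W)+11\sigma(W)\ge4\,b_1(W;\mathbf F_2)-c .$$

*Proof.* The nucleus $N$ has a Stein structure [G2]. Join $W$ to $N$ by a Weinstein one-handle. This gives an exact filling $W'$ of the fixed contact manifold $Y'=Y\#\partial N$.

Choose a concave cap $(P,\omega_P)$ for $Y'$ [EH], with contact form $\lambda_P$ on its boundary. The pair $(\omega_P,\lambda_P)$ defines a class $\Omega\in H^2(P,\partial P;\mathbf R)$. After adding a small closed form supported in the interior and rescaling, we may assume that $\Omega$ is integral.

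Scale down the Liouville form of $W'$ and attach a piece of the symplectization, so that it restricts to $\lambda_P$ on the boundary. We obtain a closed symplectic manifold $X=W'\cup P$ with an exact nucleus.

Since $\lambda_P$ extends to a primitive over $W'$, the class $[\omega_X]$ is the image of $\Omega$. So it is integral, and
$$K_X\cdot\omega_X=\langle K_P\cup\Omega,[P,\partial P]\rangle$$
does not depend on $W$.

The numbers $e(X)-e(W)$ and $\sigma(X)-\sigma(W)$ do not depend on $W$ either. By the Mayer–Vietoris sequence, $b_i(W)\le b_i(X)+b_i(Y')$ over any field. Now apply Theorem 3.4. ∎

*Proof of Theorem 2.* Keep the manifold $X$ just constructed, and write $O(1)$ for constants depending only on $(Y,\xi)$. By Theorem 3.4 and (3.4),
$$b_1(X)+b^+(X)\le2K_X^2+O(1).$$
Then (3.3) gives $b^-(X)\le9K_X^2+O(1)$. Since $K_X^2=2e(W)+3\sigma(W)+O(1)$, the inequality follows.

If $c_1(W)$ is torsion, so is $c_1(\xi)$. In that case $c_1^2(W)-2e(W)-3\sigma(W)$ is an invariant of the plane field $\xi$ [G2]. As $c_1^2(W)=0$, the number $2e+3\sigma$ is the same for all such fillings. ∎

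Theorem 2 has a consequence for mapping class groups. A fixed mapping class can have positive factorizations of arbitrarily large length [BV]. Call a positive factorization *framed* if all its curves have winding number zero for some framing of the surface. The framing may depend on the factorization.

**Corollary 4.2.** Let $S$ be a compact surface with non-empty boundary. The framed positive factorizations of a given mapping class of $S$ have bounded length.

*Proof.* By the Poincaré–Hopf theorem, a null-homologous simple closed curve has odd winding number. So the curves of a framed factorization are homologically essential. The factorization therefore defines a Stein filling $W$ of the contact manifold supported by the given open book.

The class $c_1(W)$ is represented by the cochain of winding numbers, so it vanishes. The length of the factorization is $e(W)-e(S)$, which is bounded by Theorem 2. ∎

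An aspherical elliptic surface has Euler number zero. Theorem 1 gives a symplectic version, because the term $K\cdot\omega$ can be made negligible in finite covers. We use Serre's notion of a good group. It implies that every cohomology class of positive degree with finite coefficients vanishes on a subgroup of finite index.

**Corollary 4.3.** Let $M$ be a closed aspherical symplectic four-manifold with good fundamental group. Then $|e(M)|\le2C\,K^2$. In particular, if $M$ has Kodaira dimension at most one, then $e(M)=\sigma(M)=0$.

*Proof.* We may assume that $[\omega]$ is integral. All finite covers of $M$ are minimal, and none is rational or ruled.

For each $r$, goodness gives a finite cover on which $[\omega]$ is divisible by $r$. Its degree $d$ satisfies $d\,\omega^2\ge r^2$. Theorem 1, applied to this cover with the form $\omega/r$, gives
$$d\,|e(M)|\le2+2C\Big(dK^2+\frac dr\,K\cdot\omega+1\Big).$$
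Divide by $d$ and let $r$ tend to infinity. If $K^2=0$ we get $e=0$, and then $\sigma=0$. ∎
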